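\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{The exact asymptotics of the Gelfand widths\\ of $\ell_p$-balls and Schatten balls for $1\le p<2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that random subspaces are asymptotically optimal in the theorems of Kashin, Gluskin, and Garnaev: no subspace improves on them by a fixed factor. For $1<p<2$, the Gelfand width of order $m$ of the $\ell_p^N$-ball in $\ell_2^N$ is asymptotic to $(\E|g|^{p'})^{1/p'}N^{1/p'}m^{-1/2}$ whenever $N^{2/p'}\ll m\ll N$, where $g$ is standard Gaussian. For $p=1$ it is asymptotic to $\sqrt{2\ln(N/m)/m}$ whenever $N^{1-o(1)}\le m\ll N$. We prove the corresponding formulas for Schatten classes. In particular, the width of the nuclear norm ball of $n\times n$ matrices is asymptotic to $2\sqrt{n/m}$ whenever $n\ll m\ll n^2$. The lower bounds come from a random walk in the kernel of an arbitrary measurement map.
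\end{abstract}

\noindent{\bf Key Words:} Gelfand widths, Kolmogorov widths, compressive sensing, low-rank recovery, Euclidean sections, martingales.

\medskip
\noindent{\bf AMS Subject classification:} 41A46, 46B06, 46B09.

\section{Introduction}

The Gelfand widths of $\ell_p$-balls measure how well compressible vectors can be recovered from few linear measurements. Their order was found for $p\ge1$ by Kashin, Gluskin, and Garnaev \cite{ka77,gl83,gagl84}. For $p<1$ it was stated by Donoho \cite{do06}, and the proof was completed by Foucart, Pajor, Rauhut, and Ullrich \cite{fpru}. These results say that random measurements are optimal up to a constant factor. They leave open whether a well-designed matrix can save, say, half of the measurements. In this article we show that, for $1\le p<2$ and in the ranges specified below, no matrix saves any fixed fraction of them. This determines the widths up to a factor $1+o(1)$. The known lower bounds for the $\ell_1$-ball use packing or covering arguments, which lose constant factors. Our proof constructs a nearly extremal vector in an arbitrary subspace, one small step at a time. It applies to low-rank matrix recovery as well.

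\subsection{Main Result}

Let $B_p^N$ be the unit ball of $\ell_p^N$, and let $p'$ be the conjugate exponent of $p$. For a subset $K$ of a Euclidean space $X$ with norm $\|\cdot\|_2$, the Gelfand width of order $m$ is
\[
d^m(K,X):=\inf_{A}\ \sup_{x\in K\cap\ker A}\|x\|_2 ,
\]
where $A$ runs over the linear maps from $X$ to $\R^m$. Asymptotic statements refer to arbitrary sequences of dimensions, with $p$ fixed. We write $a\sim b$ if $a/b\to1$, and $g$ denotes a standard Gaussian variable.

\begin{theorem}\label{thm:main}
Let $m\to\infty$ and $m/N\to0$.
\begin{itemize}
\item[(a)] If $1<p<2$ and $N^{2/p'}=o(m)$, then
\[
d^m(B_p^N,\ell_2^N)\sim\big(\E|g|^{p'}\big)^{1/p'}\,\frac{N^{1/p'}}{\sqrt m}.
\]
\item[(b)] If $\ln(N/m)=o(\ln m)$, then
\[
d^m(B_1^N,\ell_2^N)\sim\sqrt{\frac{2\ln(N/m)}{m}}.
\]
\end{itemize}
In both cases a Gaussian matrix $A$ attains the asymptotic value with probability tending to one.
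\end{theorem}

By duality \cite{pi85}, the same formulas hold for the Kolmogorov widths $d_m(B_2^N,\ell_{p'}^N)$. Part (b) also gives the sharp form of Kashin's theorem on Euclidean sections. Let $D(\delta,N)$ be the least constant such that $\sqrt N\|x\|_2\le D(\delta,N)\|x\|_1$ on some subspace of codimension $\lfloor\delta N\rfloor$. Then its upper and lower limits as $N\to\infty$ are both asymptotic to $\sqrt{2\ln(1/\delta)/\delta}$ as $\delta\to0$.

Next, let $S_p^n$ be the space of real $n\times n$ matrices, normed by the $\ell_p$-norm of the singular values, and let $B(S_p^n)$ be its unit ball.

\begin{theorem}\label{thm:schatten}
Let $1\le p<2$, $n^{1+2/p'}=o(m)$, and $m=o(n^2)$. Then
\[
d^m(B(S_p^n),S_2^n)\sim\beta_{p'}\,\frac{n^{1/2+1/p'}}{\sqrt m},
\qquad
\beta_r:=\Big(\frac1\pi\int_0^2t^r\sqrt{4-t^2}\,dt\Big)^{1/r},\quad \beta_\infty:=2 .
\]
A Gaussian map $A$ attains the asymptotic value with probability tending to one.
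\end{theorem}

The orders in Theorem \ref{thm:main} are those of \cite{ka77,gl83,gagl84}. For $p=1$, the explicit lower bound in \cite[Sec.~2]{fpru} has a constant of about $0.16$ in place of $\sqrt2$. The orders in Theorem \ref{thm:schatten} are due to Carl and Defant \cite{cade97}; see \cite{chku} for $p<1$. The upper bounds in both theorems, with their constants, follow from Gordon's sharp form \cite{go88} of the low $M^*$-estimate of Milman and of Pajor and Tomczak-Jaegermann \cite{pato86}. Our contribution is the matching lower bound for \emph{every} subspace.

Exact values of $d^m(B_p^N,\ell_q^N)$ are classical for $q\le p$ and for $(p,q)=(2,\infty)$; see \cite{pi85} and the account in \cite{va24}. To our knowledge, no asymptotically exact value was known in the regime of Theorems \ref{thm:main} and \ref{thm:schatten}. Optimality of random subspaces cannot be taken for granted: for the width of $B_1^N$ in $\ell_\infty^N$ they do not even give the right order \cite{gl86}.

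Theorems \ref{thm:main}(a) and \ref{thm:schatten} cover every case in which both the width and the undersampling ratio tend to zero. Theorem \ref{thm:main}(b) falls short of this, since it requires $N\le m^{1+o(1)}$. We expect the formula to hold whenever $N/m\to\infty$ and $\ln N=o(m)$, but we prove only the upper bound in that generality. We do not determine the constants for $p<1$.

\subsection{Relation to Compressive Sensing}

The best worst-case error achievable with $m$ linear measurements and an arbitrary decoder is
\[
E_m(K,X):=\inf_{A}\ \inf_{\Delta:\R^m\to X}\ \sup_{x\in K}\|x-\Delta(Ax)\|_2 .
\]
For a norm ball $K$ one has $d^m(K,X)\le E_m(K,X)\le2d^m(K,X)$, see \cite[Prop.~1.2]{fpru}, and Jung's theorem improves the factor $2$ to $\sqrt2$. Hence our lower bounds apply to all measurement maps and all decoders. Sharp results such as \cite{djmm} concern a particular random ensemble and a particular decoder, and their comparison with widths \cite[Sec.~10.3]{djmm} involves an unspecified constant. For $p>1$ we also remove the factor $\sqrt2$.

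\begin{theorem}\label{thm:Em}
Let $1<p<2$. Under the hypotheses of Theorem \ref{thm:main}(a) or Theorem \ref{thm:schatten}, the corresponding formula holds with $E_m$ in place of $d^m$.
\end{theorem}

Let us describe the idea of the lower bounds. Every subspace of codimension $m$ contains vectors made of one spike and a compensating part. A trace identity shows that, in mean square, the compensating part can be made as small as it is in a Gaussian subspace. We add up many such vectors with random signs. The spikes build up the Euclidean norm and contribute almost nothing to the $\ell_p$-norm. The compensating parts add up to a diffusion, whose $\ell_p$-norm is controlled by a second-order expansion. That expansion requires small increments, whereas the trace identity bounds only second moments. However, we may choose the step size among many dyadic scales, and for one of them the large entries are negligible.

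Several ingredients have familiar relatives. The trace identity is the one behind the Welch bound \cite{we74}, and Lemma \ref{lem:equal} is akin to Lewis's change of density \cite{le78}. Random walks in subspaces, with steps orthogonal to the current position, are used in discrepancy theory \cite{bdg19}. Smoothing a potential by the heat semigroup goes back to Lindeberg's proof of the central limit theorem.

\section{Lower Bounds}

We treat vectors and matrices together, using the following notation.
\[
\begin{array}{l|cccc}
 & X & \nu & s & \rho\\ \hline
\text{vectors} & \R^N & N & 1 & \text{law of }|g|\\
\text{matrices} & \R^{n\times n} & n & \sqrt n & \pi^{-1}\sqrt{4-t^2}\,dt\ \text{ on }[0,2]
\end{array}
\]
The singular values of a vector are the moduli of its entries. Thus every $x\in X$ has $\nu$ singular values $\sigma_i(x)$, and $\dim X=\nu s^2$. We write $\|x\|_p$ for their $\ell_p$-norm and $B_p$ for the unit ball of this norm. For an operator $H$ on $X$, the norm $\|H\|$ is the Euclidean operator norm.

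Let $G$ be a standard Gaussian element of $X$. The expected empirical distribution of the singular values of $G/s$ converges to $\rho$, weakly and with all moments. In the matrix case one also has $\E\|G/s\|_\infty^2=O(1)$; see \cite{dasz01} for both facts. With $\gamma_r:=(\int t^r\,d\rho)^{1/r}$, it follows that
\begin{equation}\label{gaussnorm}
\E\|G\|_r\le(1+o(1))\,\gamma_r\,s\,\nu^{1/r},\qquad 2\le r<\infty .
\end{equation}
For matrices this also holds for $r=\infty$, with $\gamma_\infty=2$. Note that $\gamma_r\ge\gamma_2=1$.

The lower bounds in our theorems follow from the next two statements.

\begin{proposition}\label{prop:l1}
If $N/m\to\infty$ and $\ln(N/m)=o(\ln m)$, then
\[
d^m(B_1^N,\ell_2^N)\ge(1-o(1))\sqrt{2\ln(N/m)/m}.
\]
\end{proposition}

\begin{proposition}\label{prop:lp}
Let $1<q<2$ and $1\le p\le q$. If $s\nu^{1/p'}=o(\sqrt m)$ and $m=o(\nu s^2)$, then
\[
d^m(B_p,X)\ge(1-o(1))\,\gamma_{q'}\,\frac{s\,\nu^{1/p'}}{\sqrt m}.
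\]
\end{proposition}

For $p>1$ we use Proposition \ref{prop:lp} with $q=p$. For the nuclear norm we take $p=1$ and let $q$ decrease to $1$, so that $\gamma_{q'}\to2$.

Our first lemma produces a spike and its compensating part.

\begin{lemma}\label{lem:trace}
Let $V\subset X$ be a subspace of codimension at most $k$. Let $H$ be a positive definite operator on $X$, with an orthonormal eigenbasis $(b_j)$ and eigenvalues $\lambda_j$. Let $e$ be the random vector equal to $b_j$ with probability $\lambda_j/\tr H$. Then there is a linear function $\zeta$ of $e$ such that
\[
e-H\zeta\in V,\qquad
\E\ip{\zeta}{H\zeta}\le\frac{k}{\tr H},\qquad
\E\|e-H\zeta\|_2\ge1-\frac{k\|H\|}{\tr H}.
\]
\end{lemma}

\begin{proof}
Write $V=\ker B$ with $B$ surjective, and put $M:=B^*(BHB^*)^{-1}B$ and $\zeta:=Me$. Then $BH\zeta=Be$. The operator $P:=H^{1/2}MH^{1/2}$ is an orthogonal projection of rank at most $k$. Since $MHM=M$ and $\E\,e\otimes e=H/\tr H$, we get
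\[
\E\ip{\zeta}{H\zeta}=\frac{\tr P}{\tr H}\le\frac k{\tr H},\qquad
\E\ip{e}{H\zeta}=\frac{\tr(PH)}{\tr H}\le\frac{k\|H\|}{\tr H}.
\]
It remains to note that $\|e-H\zeta\|_2\ge1-\ip e{H\zeta}$.
\end{proof}

For vectors, we can prescribe how the variance is distributed over the coordinates.

\begin{lemma}\label{lem:equal}
Let $V\subset\R^N$ have codimension at most $k$, let $w\in[0,\infty)^N$, and put $h:=\|w\|_1/\sqrt{k+1}$. There is a random pair $(e,\xi)$ with finitely many values, where $e$ is a canonical basis vector, such that
\[
\xi-he\in V\qquad\text{and}\qquad\E\,\xi_i^2\le w_i^2\quad\text{for all }i.
\]
\end{lemma}

\begin{proof}
The case $w=0$ is trivial. After restricting to the support of $w$, we may assume that all $w_i$ are positive. Let $\mathcal C$ be the set of $c\in\R^N$ for which some finitely valued pair with $\xi-he\in V$ satisfies $\E\,\xi_i^2\le c_i$ for all $i$. This set is nonempty and stable under increasing coordinates. It is convex because distributions can be mixed.

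Suppose that $(w_i^2)\notin\mathcal C$. By separation there is a nonzero $\alpha\in[0,\infty)^N$ with $\sum\alpha_ic_i\ge\sum\alpha_iw_i^2>0$ on $\mathcal C$. Since $\mathcal C\subset[0,\infty)^N$, we can increase $\alpha$ slightly so that all $\alpha_i$ are positive and
\[
\sum_i\alpha_ic_i>\frac k{k+1}\sum_i\alpha_iw_i^2,\qquad c\in\mathcal C.
\]
Apply Lemma \ref{lem:trace} with $H=\operatorname{diag}(1/\alpha_i)$ and the canonical basis, and put $\xi:=hH\zeta$. By the Cauchy--Schwarz inequality,
\[
\sum_i\alpha_i\E\,\xi_i^2=h^2\,\E\ip\zeta{H\zeta}
\le\frac k{k+1}\,\frac{\|w\|_1^2}{\sum_i1/\alpha_i}
\le\frac k{k+1}\sum_i\alpha_iw_i^2 ,
\]
a contradiction.
\end{proof}

The next lemma selects a step size for which large entries cost little.

\begin{lemma}\label{lem:scale}
Let $1\le q<2$ and $\theta>0$, and let $\mu$ be a measure on $[0,\infty)$ with $\int t^2d\mu\le M$. Among any $K$ distinct powers of $2$ there is one, $\eta$, such that
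\[
\int_{\{\eta t>\theta\}}(\eta t)^q\,d\mu(t)\le\frac{\theta^{q-2}}{1-2^{q-2}}\,\frac{\eta^2M}{K}.
\]
\end{lemma}

\begin{proof}
For fixed $t>0$, the sum of $\eta^{q-2}t^q$ over all powers of two $\eta>\theta/t$ is at most $\theta^{q-2}t^2/(1-2^{q-2})$. Integrate and take the smallest of the $K$ terms.
\end{proof}

Both propositions are proved by a random walk $x$ in $\ker A$ with a clock $\tau$, which starts at $0$. At each step, the current state determines a step size $\eta$ and the distribution of the increment $\delta x$. Then $x$ is replaced by $x+\delta x$ and $\tau$ by $\tau+\eta^2$. Each increment contains an independent uniform sign $\chi\in\{-1,1\}$. We write $\E'$ for expectation conditional on the past, and a star marks the value of a quantity when the walk stops. Sums without an index run over all steps, with the state evaluated at the beginning of the step. The number of steps is bounded, and each step has finitely many outcomes.

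The increment is always taken in the subspace
\begin{equation}\label{defV}
V:=\ker A\cap x^\perp ,
\end{equation}
whose codimension is at most $m+1$. Hence $\|x^*\|_2^2\ge\sum\|\delta x\|_2^2$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{pyth}
\sqrt{\tau^*}\,\|x^*\|_2\ge\sum\eta\,\|\delta x\|_2 .
\end{equation}
We will conclude by means of the inequality
\begin{equation}\label{ratio}
\E\|x^*\|_2\le\E\|x^*\|_p\cdot\sup_{x\in B_p\cap\ker A}\|x\|_2 .
\end{equation}
All error terms below are uniform in $A$.

\begin{proof}[Proof of Proposition \ref{prop:l1}]
Fix $0<\theta<1/4$ and $A\in\R^{m\times N}$, and put
\[
L:=\ln(N/m),\qquad T:=2(1-3\theta)L,\qquad K:=\lfloor\tfrac14\log_2m\rfloor,\qquad b:=\theta^2/m .
\]

\emph{The walk.} An extreme point of $\ker A\cap[-1,1]^N$ has at least $N-m$ entries of modulus one. Normalizing it, we obtain $x^0\in\ker A$ with $\|x^0\|_1=1$ and $\|x^0\|_\infty\le2/N$. After changing the signs of some columns of $A$, we may assume that $x^0\ge0$. Besides $x$ we keep track of a vector $v\ge0$, and we start with $x=v=x^0$.

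Call a coordinate \emph{frozen} if $v_i>b$. Put $w_i:=0$ for frozen coordinates and $w_i:=v_i$ otherwise. Let $(e,\xi)$ be given by Lemma \ref{lem:equal} for $w$ and the subspace \eqref{defV}, with $h=\|w\|_1/\sqrt{m+2}$. Note that $\xi_i=0$ whenever $w_i=0$. Let $\mu$ be the sum, over $w_i>0$, of $w_i$ times the law of $|\xi_i|/w_i$. Its second moment is at most $\|w\|_1$. Lemma \ref{lem:scale} with $q=1$ gives $\eta\in\{2^{-1},\dots,2^{-K}\}$ with
\begin{equation}\label{large1}
\E'\sum_i\eta|\xi_i|\,\mathbf 1_{\{\eta|\xi_i|>\theta w_i\}}\le\frac{2\eta^2}{\theta K}\|w\|_1 .
\end{equation}
We make the step
\[
\delta x:=\chi\eta(\xi-he),\qquad
\delta v_i:=\chi\eta\,\xi_i\,\mathbf 1_{\{\eta|\xi_i|\le\theta w_i\}},
\]
and we stop as soon as $\tau>T-1$. Thus $T-1<\tau^*\le T$.

Each $v_i$ is a nonnegative martingale, and it no longer changes once $i$ is frozen. Since the step sizes are determined by the past, we have
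\begin{equation}\label{mass}
\E\|v^*\|_1=1,\qquad
\E\sum\eta^2\|v\|_1=\E\big(\tau^*\|v^*\|_1\big)\in[T-1,T].
\end{equation}

\emph{The $\ell_1$-norm.} The height of the spike is $\eta h\le2^K\eta^2h\le m^{-1/4}\eta^2\|w\|_1$. Combining this with \eqref{large1} and \eqref{mass}, we obtain
\begin{equation}\label{l1norm}
\E\|x^*\|_1\le1+\E\sum\|\delta x-\delta v\|_1\le1+\Big(\frac2{\theta K}+m^{-1/4}\Big)T=1+o(1).
\end{equation}
Here we used $L=o(\ln m)$.

\emph{The frozen mass.} Put $\lambda:=\theta(1+\theta)/(2(1-\theta))$. Taylor's formula gives
\[
(1+t)^{1+\theta}\le1+(1+\theta)t+\lambda t^2,\qquad|t|\le\theta .
\]
The increment $\delta v_i$ has conditional mean zero, modulus at most $\theta v_i$, and conditional second moment at most $\eta^2v_i^2$. Therefore $\exp(-\lambda\tau)\sum_iv_i^{1+\theta}$ is a supermartingale. Its initial value is at most $(2/N)^\theta$. Moreover $\lambda T\le\theta(1-\theta)L$, because $(1+\theta)(1-3\theta)\le(1-\theta)^2$. The final frozen mass $F:=\sum_iv_i^*\mathbf 1_{\{v_i^*>b\}}$ thus satisfies
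\begin{equation}\label{frozen}
\E F\le b^{-\theta}\,\E\sum_i(v_i^*)^{1+\theta}
\le\Big(\frac{2m}{\theta^2N}\Big)^\theta\exp(\lambda T)
\le\Big(\frac2{\theta^2}\Big)^\theta\exp(-\theta^2L)=o(1).
\end{equation}

\emph{The $\ell_2$-norm.} At every step we have $\E'\|\delta x\|_2\ge\eta(h-\|w\|_2)$, as well as
\[
\|w\|_1\ge\|v\|_1-F,\qquad
\|w\|_2\le\sqrt{b\|v\|_1}\le\frac\theta{\sqrt m}\,\frac{1+\|v\|_1}2 .
\]
It follows from \eqref{pyth}, \eqref{mass}, and \eqref{frozen} that
\[
\sqrt T\,\E\|x^*\|_2\ge\E\sum\eta^2(h-\|w\|_2)
\ge\frac{T-1-T\,\E F}{\sqrt{m+2}}-\frac{\theta T}{\sqrt m}
=(1-\theta-o(1))\frac T{\sqrt m}.
\]
By \eqref{ratio} and \eqref{l1norm}, the width is at least $(1-\theta-o(1))\sqrt{2(1-3\theta)L/m}$. Since $\theta$ can be arbitrarily small, the proposition follows.
\end{proof}

For Proposition \ref{prop:lp} we replace the coordinatewise analysis by a convex potential. Fix $1<q<2$, $r:=q'$, and $\eps>0$. Choose an even function $\varphi$ with $\varphi(0)=0$ such that $\varphi''$ is smooth, positive, and constant outside a compact set, and such that
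\begin{equation}\label{phi}
\varphi(t)\le\frac{|t|^r}r+\eps\quad(t\in\R),\qquad
\int\varphi\,d\rho\ge\frac{\gamma_r^r}r-\eps .
\end{equation}
Since $r>2$, it suffices to take for $\varphi''$ a close uniform approximation of $\min\{(r-1)|t|^{r-2},R\}$, with $R$ large, that equals $R$ near infinity. For $z,v\in X$ and $0\le\tau\le1$, define
\[
\Phi(z):=\sum_{i=1}^\nu\varphi(\sigma_i(z)),\qquad
\Phi_\tau(z):=\E\,\Phi\big(z+\sqrt{1-\tau}\,G/s\big),\qquad
\Psi_\tau(v):=\sup_{z\in X}\big(\ip vz-\Phi_\tau(z)\big).
\]
With $H_\tau(z):=\nabla^2\Phi_\tau(z)$, the heat equation reads
\begin{equation}\label{heat}
\partial_\tau\Phi_\tau(z)=-\frac{\tr H_\tau(z)}{2s^2}.
\end{equation}
In the rest of this section, $c$ and $C$ denote positive constants that depend only on $\varphi$ and $q$. Their values may change from line to line.

\begin{lemma}\label{lem:hess}
For $0\le\tau\le\tau'\le1$ and $z,z',y\in X$, the following statements hold.
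\begin{itemize}
\item[(i)] $cI\le H_\tau(z)\le CI$, and $\|H_\tau(z)y\|_t\le C\|y\|_t$ for all $1\le t\le\infty$.
\item[(ii)] $\|H_\tau(z)-H_{\tau'}(z')\|\le C\big(\|z-z'\|_\infty+\sqrt{\tau'-\tau}\big)$.
\item[(iii)] $\|\nabla\Phi_\tau(z)-\nabla\Phi_{\tau'}(z)\|_2\le C(\tau'-\tau)\sqrt\nu$.
\item[(iv)] $H_\tau(z)$ has an orthonormal eigenbasis for which the random vector $e$ of Lemma \ref{lem:trace} satisfies $\E\|e\|_p^p\le C$ for all $1\le p\le2$.
\end{itemize}
\end{lemma}

\begin{proof}
We give the proof for matrices. For vectors the Hessians are diagonal, so (iv) is trivial, and (i)--(iii) follow by applying the case $n=1$ to each coordinate.

Let $\hat z:=\big(\begin{smallmatrix}0&z\\z^T&0\end{smallmatrix}\big)$, so that $\Phi(z)=\frac12\tr\varphi(\hat z)$. Write $\varphi''(t)=R+\int\kappa(\lambda)\exp(i\lambda t)\,d\lambda$ with a Schwartz function $\kappa$. Duhamel's formula yields
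\begin{equation}\label{duhamel}
\ip{y'}{H_1(z)y}=R\ip{y'}y+\frac12\int_\R\kappa(\lambda)\int_0^1
\tr\big(\exp(i\lambda u\hat z)\,\hat y\,\exp(i\lambda(1-u)\hat z)\,\hat y'\big)\,du\,d\lambda .
\end{equation}
In an eigenbasis of $\hat z$, with eigenvalues $\alpha_j$, this gives
\[
\ip y{H_1(z)y}=\frac12\sum_{j,l}\hat y_{jl}^2\int_0^1\varphi''(u\alpha_j+(1-u)\alpha_l)\,du .
\]
Hence $cI\le H_1(z)\le CI$. H\"older's inequality for Schatten norms, applied to \eqref{duhamel}, gives the second part of (i) for $\tau=1$. Since $\|\exp(i\lambda\hat z)-\exp(i\lambda\hat z')\|_\infty\le|\lambda|\,\|z-z'\|_\infty$, formula \eqref{duhamel} also gives $\|H_1(z)-H_1(z')\|\le C\|z-z'\|_\infty$. These bounds survive averaging over translates. This proves (i), and (ii) for $\tau=\tau'$.

Put $Y:=\sqrt{\tau'-\tau}\,G/s$, so that $\Phi_\tau(z)=\E\,\Phi_{\tau'}(z+Y)$. Then $\|H_\tau(z)-H_{\tau'}(z)\|\le C\,\E\|Y\|_\infty$, which completes (ii). Statement (iii) follows from
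\[
\|\nabla\Phi_\tau(z)-\nabla\Phi_{\tau'}(z)\|_2
\le\E\|\nabla\Phi_{\tau'}(z+Y)-\nabla\Phi_{\tau'}(z)-H_{\tau'}(z)Y\|_2
\le C\,\E\big(\|Y\|_\infty\|Y\|_2\big).
\]

For (iv), note that $\Phi_\tau$ is invariant under left and right multiplication by orthogonal matrices. We may therefore assume that $z$ is diagonal. Then $H_\tau(z)$ commutes with $y\mapsto SyS$ for every diagonal sign matrix $S$, so it preserves the joint eigenspaces of these maps. These are the space of diagonal matrices and, for each $j<l$, the space of matrices supported on $\{(j,l),(l,j)\}$. We obtain an eigenbasis with $n^2-n$ elements of rank at most two, for which $\|\cdot\|_p^p\le2$. The other $n$ elements satisfy $\|\cdot\|_p^p\le n$, and their total probability is at most $C/n$ by (i).
\end{proof}

The last auxiliary result bounds the change of the potential in one step.

\begin{lemma}\label{lem:step}
Let $v\in X$, let $z$ be the solution of $\nabla\Phi_\tau(z)=v$, and put $H:=H_\tau(z)$ and $a:=\tr H/s^2$. If $0<\eta\le\theta\le1$, $\tau':=\tau+\eta^2\le1$, and $\|y\|_\infty\le\theta$, then
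\[
\Psi_{\tau'}(v+Hy)\le\Psi_\tau(v)+\ip z{Hy}+\frac12\ip y{Hy}+\frac12\eta^2a+C\theta\big(\|y\|_2^2+\eta^2\nu\big).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:hess}(i), the functions $\Phi_\tau$ are strongly convex. In particular $z$ exists and is unique, and $\Psi_\tau(v)=\ip vz-\Phi_\tau(z)$. Put $v':=v+Hy$ and $z':=z+y$. Strong convexity at $z'$ gives
\[
\Psi_{\tau'}(v')\le\ip{v'}{z'}-\Phi_{\tau'}(z')+C\|v'-\nabla\Phi_{\tau'}(z')\|_2^2 .
\]
By parts (ii) and (iii) of that lemma,
\[
\|v'-\nabla\Phi_{\tau'}(z')\|_2\le C\big(\theta\|y\|_2+\eta^2\sqrt\nu\big).
\]
By \eqref{heat}, part (ii), and Taylor's formula,
\[
\Phi_{\tau'}(z')\ge\Phi_\tau(z)+\ip vy+\frac12\ip y{Hy}-\frac12\eta^2a-C\theta\big(\|y\|_2^2+\eta^2\nu\big).
\]
The claim follows on expanding $\ip{v'}{z'}=\ip vz+\ip vy+\ip z{Hy}+\ip y{Hy}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lp}]
Fix $\eps$ and $\varphi$ as above, and a small power of two $\theta$, to be specified in terms of $\eps$ and $\varphi$. Let the integer $K$ tend to infinity so slowly that $\eta_0:=\theta2^{-K}$ satisfies
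\begin{equation}\label{Kslow}
\eta_0^{p-2}\big(s\nu^{1/p'}/\sqrt m\big)^p\to0 .
\end{equation}
Let $A:X\to\R^m$ be linear.

\emph{The walk.} We maintain a decomposition $x=v+\omega+u$, in which all terms start at $0$. Given the current $v$ and $\tau$, let $z$, $H$, and $a$ be as in Lemma \ref{lem:step}, so that $c\nu\le a\le C\nu$. Apply Lemma \ref{lem:trace} to $H$ and the subspace \eqref{defV}, using the eigenbasis of Lemma \ref{lem:hess}(iv). Put $h:=as/\sqrt{m+1}$ and $\xi:=h\zeta$. Since $m=o(\nu s^2)$, we have
\begin{equation}\label{stepfacts}
H\xi-he\in V,\qquad\E'\ip\xi{H\xi}\le a,\qquad\E'\|H\xi-he\|_2\ge(1-o(1))h .
\end{equation}
In particular $\E'\|\xi\|_2^2\le C\nu$.

For a step size $\eta$, use the singular value decomposition to write $\eta\xi=y+y^+$, where $y^+$ collects the singular values larger than $\theta$. Apply Lemma \ref{lem:scale} to the expected counting measure of the singular values of $\xi$. It provides $\eta\in\{\theta2^{-1},\dots,\theta2^{-K}\}$ with
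\begin{equation}\label{largeq}
\E'\|y^+\|_q^q\le C\theta^{q-2}\eta^2\nu/K=o(1)\,\eta^2\nu .
\end{equation}
We make the step
\[
\delta v:=\chi Hy,\qquad\delta\omega:=\chi Hy^+,\qquad\delta u:=-\chi\eta he ,
\]
so that $\delta x=\chi\eta(H\xi-he)\in V$. We stop as soon as $\tau>1-\theta^2$. Thus $1-\theta^2<\tau^*\le1$.

\emph{The Euclidean norm.} Put $J:=\E\sum\eta^2a$. By \eqref{pyth} and \eqref{stepfacts},
\begin{equation}\label{l2norm}
\E\|x^*\|_2\ge(1-o(1))\,\frac{sJ}{\sqrt m}.
\end{equation}

\emph{The negligible terms.} For $1\le t\le2$, the inequality of Clarkson and McCarthy \cite{mc67} states that
\[
\|f+f'\|_t^t+\|f-f'\|_t^t\le2\big(\|f\|_t^t+\|f'\|_t^t\big),\qquad f,f'\in X .
\]
Averaging over the sign $\chi$ at each step, and using Lemma \ref{lem:hess}(i) and \eqref{largeq}, we get
\[
\E\|\omega^*\|_q^q\le\E\sum\|Hy^+\|_q^q=o(\nu).
\]
In the same way, Lemma \ref{lem:hess}(iv) and \eqref{Kslow} give
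\[
\E\|u^*\|_p^p\le C\,\E\sum(\eta h)^p\le C\eta_0^{p-2}\Big(\frac{\nu s}{\sqrt m}\Big)^p=o(\nu).
\]
Since $\nu^{1/p'}\|\cdot\|_p\le\nu^{1/r}\|\cdot\|_q$, we conclude that
\begin{equation}\label{onlyv}
\nu^{1/p'}\,\E\|x^*\|_p\le\nu^{1/r}\,\E\|v^*\|_q+o(\nu).
\end{equation}

\emph{The main term.} We have $\|y\|_\infty\le\theta$, and the nonzero singular values of $y^+$ exceed $\theta$. Hence
\[
|\ip y{Hy^+}|\le C\theta\|y^+\|_1\le C\theta^{2-q}\|y^+\|_q^q .
\]
Also $\ip y{Hy}\le\eta^2\ip\xi{H\xi}+2|\ip y{Hy^+}|$. So \eqref{stepfacts} and \eqref{largeq} imply
\[
\E'\ip y{Hy}\le\eta^2a+o(1)\,\eta^2\nu,\qquad\E'\|y\|_2^2\le C\eta^2\nu .
\]
Now apply Lemma \ref{lem:step} to $\chi y$. The linear term has conditional mean zero. Summing over all steps, we obtain
\begin{equation}\label{potential}
\E\,\Psi_{\tau^*}(v^*)\le\Psi_0(0)+J+(C\theta+o(1))\nu .
\end{equation}
The function $\Phi_0$ is even and convex, so \eqref{phi} gives
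\[
\Psi_0(0)=-\Phi_0(0)=-\E\,\Phi(G/s)\le-\Big(\frac{\gamma_r^r}r-\eps-o(1)\Big)\nu .
\]
On the other hand, \eqref{heat} and \eqref{phi} show that $\Phi_{\tau^*}(z)\le\|z\|_r^r/r+(\eps+C\theta^2)\nu$ for all $z$. Therefore
\[
\Psi_{\tau^*}(v^*)\ge\frac{\|v^*\|_q^q}q-(\eps+C\theta^2)\nu .
\]
Choose $\theta$ so small that the terms $C\theta$ and $C\theta^2$ above add up to at most $\eps$. Then Young's inequality and \eqref{potential} give, in large dimensions,
\begin{equation}\label{young}
\gamma_r\nu^{1/r}\,\E\|v^*\|_q\le\frac{\E\|v^*\|_q^q}q+\frac{\gamma_r^r\nu}r\le J+4\eps\nu .
\end{equation}

By \eqref{onlyv} and \eqref{young}, we eventually have $\gamma_r\nu^{1/p'}\E\|x^*\|_p\le J+5\eps\nu$. Inequality \eqref{young} also shows that $J+5\eps\nu\ge\nu/r$. Together with \eqref{ratio} and \eqref{l2norm}, this yields
\[
d^m(B_p,X)\ge(1-o(1))\,\frac{J}{J+5\eps\nu}\,\frac{\gamma_rs\nu^{1/p'}}{\sqrt m}
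\ge(1-5r\eps-o(1))\,\frac{\gamma_rs\nu^{1/p'}}{\sqrt m}.
\]
As $\eps>0$ was arbitrary, the proof is complete.
\end{proof}

\begin{remark}
The hypothesis $\ln(N/m)=o(\ln m)$ in Proposition \ref{prop:l1} is needed only for \eqref{l1norm}. That walk runs for a time of order $\ln(N/m)$, while the number of available step sizes is of order $\ln m$. The walk in Proposition \ref{prop:lp} runs for unit time, which is why no such restriction appears there.
\end{remark}

\section{Upper Bounds}

In this section, $A:X\to\R^m$ has independent centered Gaussian entries of variance $1/m$. We first recall how the upper bounds in Theorems \ref{thm:main} and \ref{thm:schatten} follow from Gordon's work, and then prove Theorem \ref{thm:Em}.

For a nonempty compact set $U\subset X$, put $W(U):=\E\sup_{x\in U}\ip Gx$ and $\operatorname{rad}(U):=\sup_{x\in U}\|x\|_2$. The inequalities of Chevet and Gordon \cite{go85,go88} state that
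\begin{align}
\E\sup_{x\in U}\|Ax\|_2&\le\operatorname{rad}(U)+\frac{W(U)}{\sqrt m},\label{gordonup}\\
\E\inf_{x\in U}\|Ax\|_2&\ge\sqrt{\frac m{m+1}}-\frac{W(U)}{\sqrt m}\qquad\text{if $U$ lies in the unit sphere.}\label{gordonlow}
\end{align}
By the Gaussian Poincar\'e inequality, the supremum and the infimum both have standard deviation at most $\operatorname{rad}(U)/\sqrt m$.

\begin{proposition}
Let $\ell$ denote the right-hand side of one of the three formulas in Theorems \ref{thm:main} and \ref{thm:schatten}. Under the corresponding hypotheses,
\[
\sup_{x\in B_p\cap\ker A}\|x\|_2\le(1+o(1))\,\ell
\]
with probability tending to one. In the case of Theorem \ref{thm:main}(b), it suffices that $m\to\infty$ and $N/m\to\infty$.
\end{proposition}

\begin{proof}
Fix $0<\eps<1$ and put $U:=\{x:\|x\|_2=1,\ \|x\|_p\le(1-\eps)/\ell\}$. We must show that $\ker A$ misses $U$ with probability tending to one, and we may assume that $U$ is nonempty. By \eqref{gordonlow}, it is enough to check that $W(U)\le(1-\eps+o(1))\sqrt m$. Except for the $\ell_1$-ball, this follows from H\"older's inequality and \eqref{gaussnorm}.

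For the $\ell_1$-ball, put $t:=\sqrt{2\ln(N/m)}$. The tail bound $\mathbb P(|g|>t+u)\le\exp(-t^2/2-tu)$ gives $\E(|g|-t)_+^2\le2m/(Nt^2)$. Truncating the entries of $G$ at $\pm t$, we find
\[
W(U)\le\frac{(1-\eps)t}{\ell}+\big(N\,\E(|g|-t)_+^2\big)^{1/2}\le\Big(1-\eps+\frac{\sqrt2}t\Big)\sqrt m .\qedhere
\]
\end{proof}

Together with Propositions \ref{prop:l1} and \ref{prop:lp}, this proves Theorems \ref{thm:main} and \ref{thm:schatten}.

\begin{proof}[Proof of Theorem \ref{thm:Em}]
Put $r:=p'$ and $\ell:=\gamma_rs\nu^{1/r}/\sqrt m$, so that $\ell\to0$. Since $E_m\ge d^m$, only the upper bound is needed. We show that, with probability tending to one, every nonempty fiber $\{x\in B_p:Ax=y\}$ lies in a ball of radius $(1+o(1))\ell$. The decoder then returns the center of this ball.

Let $U_k$ be the set of Euclidean unit vectors with at most $k$ nonzero singular values. Define $k_0$ by $k_0^{1/2-1/r}=1/\ell$. The hypotheses imply $k_0\to\infty$ and $k_0=o(\nu)$. By H\"older's inequality and \eqref{gaussnorm},
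\[
W(U_k)\le k^{\frac12-\frac1{2r}}\,\E\|G\|_{2r}
=O(\sqrt m)\,\Big(\frac k{k_0}\Big)^{\frac12-\frac1{2r}}\Big(\frac{k_0}\nu\Big)^{\frac1{2r}} .
\]
Hence we can let an integer $M$ tend to infinity so slowly that $k:=\lceil Mk_0\rceil$ satisfies $W(U_{Mk})=o(\sqrt m)$.

Split each $x\in B_p$ as $x=u+v$, where $u$ carries the $k$ largest singular values. Then $v\in B_p$ and $\|v\|_2\le k^{1/2-1/p}=o(\ell)$. By \eqref{gordonup} and \eqref{gordonlow}, with probability tending to one,
\begin{equation}\label{event}
\|Av\|_2\le(1+o(1))\ell\quad\text{for all such }v,\qquad
\inf_{f\in U_{Mk}}\|Af\|_2\ge1-o(1).
\end{equation}
Assume \eqref{event}, and let $x_j=u_j+v_j$, $1\le j\le M$, belong to the fiber over $y$. Denote averages over $j$ by a bar. Each $u_j-\bar u$ has at most $Mk$ nonzero singular values. Since $Au_j-y=-Av_j$, we get
\[
\frac{1-o(1)}M\sum_j\|u_j-\bar u\|_2^2\le\frac1M\sum_j\|Au_j-A\bar u\|_2^2
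\le\frac1M\sum_j\|Au_j-y\|_2^2\le(1+o(1))\ell^2 .
\]
As $\|v_j\|_2=o(\ell)$, it follows that $M^{-1}\sum_j\|x_j-\bar x\|_2^2\le(1+o(1))\ell^2$.

Now draw the $x_j$ independently from a probability measure on the fiber. The expectation of the left-hand side is $1-1/M$ times the variance of that measure. So every probability measure on the fiber has variance at most $(1+o(1))\ell^2$. By the minimax theorem, the largest such variance is the squared radius of the smallest ball containing the fiber.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{bdg19} N.~Bansal, D.~Dadush, and S.~Garg. An algorithm for Koml\'os conjecture matching Banaszczyk's bound. \emph{SIAM J. Comput.} 48 (2019), 534--553.

\bibitem{cade97} B.~Carl and A.~Defant. Asymptotic estimates for approximation quantities of tensor product identities. \emph{J. Approx. Theory} 88 (1997), 228--256.

\bibitem{chku} J.~A.~Ch\'avez-Dom\'inguez and D.~Kutzarova. Stability of low-rank matrix recovery and its connections to Banach space geometry. arXiv:1406.6712.

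\bibitem{dasz01} K.~R.~Davidson and S.~J.~Szarek. Local operator theory, random matrices and Banach spaces. In \emph{Handbook of the Geometry of Banach Spaces}, Vol.~I, North-Holland, 2001, 317--366.

\bibitem{do06} D.~L.~Donoho. Compressed sensing. \emph{IEEE Trans. Inform. Theory} 52 (2006), 1289--1306.

\bibitem{djmm} D.~L.~Donoho, I.~Johnstone, A.~Maleki, and A.~Montanari. Compressed sensing over $\ell_p$-balls: minimax mean square error. arXiv:1103.1943.

\bibitem{fpru} S.~Foucart, A.~Pajor, H.~Rauhut, and T.~Ullrich. The Gelfand widths of $\ell_p$-balls for $0<p\le1$. \emph{J. Complexity} 26 (2010), 629--640.

\bibitem{gagl84} A.~Yu.~Garnaev and E.~D.~Gluskin. On widths of the Euclidean ball. \emph{Dokl. Akad. Nauk SSSR} 277 (1984), 1048--1052.

\bibitem{gl83} E.~D.~Gluskin. Norms of random matrices and widths of finite-dimensional sets. \emph{Mat. Sb.} 120 (1983), 180--189.

\bibitem{gl86} E.~D.~Gluskin. The octahedron is badly approximated by random subspaces. \emph{Funct. Anal. Appl.} 20 (1986), 11--16.

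\bibitem{go85} Y.~Gordon. Some inequalities for Gaussian processes and applications. \emph{Israel J. Math.} 50 (1985), 265--289.

\bibitem{go88} Y.~Gordon. On Milman's inequality and random subspaces which escape through a mesh in $\R^n$. In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 1317, Springer, 1988, 84--106.

\bibitem{ka77} B.~S.~Kashin. Diameters of some finite-dimensional sets and classes of smooth functions. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 41 (1977), 334--351.

\bibitem{le78} D.~R.~Lewis. Finite dimensional subspaces of $L_p$. \emph{Studia Math.} 63 (1978), 207--212.

\bibitem{mc67} C.~A.~McCarthy. $c_p$. \emph{Israel J. Math.} 5 (1967), 249--271.

\bibitem{pato86} A.~Pajor and N.~Tomczak-Jaegermann. Subspaces of small codimension of finite-dimensional Banach spaces. \emph{Proc. Amer. Math. Soc.} 97 (1986), 637--642.

\bibitem{pi85} A.~Pinkus. \emph{$n$-Widths in Approximation Theory}. Springer, 1985.

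\bibitem{va24} A.~A.~Vasil'eva. Estimates for the Gelfand widths of intersections of finite-dimensional balls. arXiv:2411.14799.

\bibitem{we74} L.~R.~Welch. Lower bounds on the maximum cross correlation of signals. \emph{IEEE Trans. Inform. Theory} 20 (1974), 397--399.
\end{thebibliography}

\end{document}
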